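\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\be}{\mathbf E}
\newcommand{\bp}{\mathbf P}
\newcommand{\av}{\overline{\mathbf E}}
\newcommand{\ch}{\mathcal H}
\newcommand{\cn}{\mathcal N}
\newcommand{\cf}{\mathcal F}
\newcommand{\cc}{\mathcal C}
\newcommand{\cq}{\mathcal Q}
\newcommand{\cd}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vs}{\varsigma}
\newcommand{\vt}{\vartheta}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
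\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Critical regularity for the rough heat equation]
{Stochastic heat equation with rough noise in space:\\ the critical regularity of the coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact H\"older regularity of the coefficient $\si$ that is needed to solve the stochastic heat equation on the real line, when the noise is Brownian in time and fractional in space with Hurst parameter $H\in(\frac14,\frac12)$. If $\si$ is nondegenerate and H\"older continuous of order $\ga>\frac1{2H}-1$, a solution exists and is unique in law. For each $\ga\le\frac1{2H}-1$ we exhibit a nondegenerate coefficient of order $\ga$ for which there is no solution. Earlier uniqueness theorems for this noise require at least one more derivative of $\si$. The main tool is a H\"older estimate for the kernel of the Hessian in an approximating Kolmogorov equation.
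\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The object of this article is the It\^o equation
\begin{equation}\label{spde}
\frac{\partial u}{\partial t}=\frac12\frac{\partial^2u}{\partial x^2}+\si(u)\dot W,\qquad t\ge0,\quad x\in\R,
\end{equation}
driven by the mixed derivative $\dot W$ of a centered Gaussian field such that
\begin{equation}\label{cov}
\be[W(s,x)W(t,y)]=\tfrac12\big(|x|^{2H}+|y|^{2H}-|x-y|^{2H}\big)(s\wedge t),\qquad \tfrac14<H<\tfrac12 .
\end{equation}
We ask for which coefficients $\si$ this equation determines a random field. For nondegenerate H\"older coefficients the answer is given by the exponent
\[
\ga_H=\frac1{2H}-1\in(0,1).
\]
Above $\ga_H$ the equation is well posed in law. At $\ga_H$ and below, it may have no solution. Let us discuss the two statements in turn.

\medskip\noindent
\textbf{(1)} Affine coefficients were treated by Balan, Jolis and Quer-Sardanyons \cite{BJQ}. The nonlinear theory starts with Hu, Huang, L\^e, Nualart and Tindel \cite{HHLNT}, who proved strong existence and uniqueness for decaying initial data when $\si'$ is Lipschitz and $\si(0)=0$. Hu and Wang \cite{HW} constructed weak solutions for all Lipschitz coefficients. Their uniqueness theorem concerns coefficients $\si(t,x,u)$ whose second derivative in $u$ decays as $|x|\to\infty$. For the analogous equation on the circle, Gerencs\'er \cite{Ge} obtained weak existence for $\si\in C^\ga$ and strong well-posedness for $\si\in C^{1+\ga}$, in both cases with $\ga>\ga_H$. Thus a full derivative separates existence from uniqueness, and these results leave uniqueness open even for Lipschitz coefficients. The reason is that the It\^o isometry measures $\si(u)-\si(v)$ in a Sobolev norm of positive order.

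More is known for space-time white noise. Pathwise uniqueness holds for $\ga>\frac34$ by Mytnik and Perkins \cite{MP}. For $\ga<\frac34$, uniqueness in law can fail if $\si$ has a zero \cite{MMP}. Han \cite{Han1,Han2} recently proved uniqueness in law on the circle for nondegenerate coefficients of any positive H\"older order, by a generalized coupling. That proof uses the fact that the covariance of $\si(u)\dot W$ is multiplication by $\si(u)^2$. For the noise \eqref{cov}, the covariance is a nonlocal operator of positive order, and it depends on the increments of $\si(u)$ at all scales.

We prove that the derivative in question is not needed for uniqueness in law. Suppose that
\[
|\si(a)-\si(a')|\le L\big(|a-a'|^\ga+|a-a'|\big)\ \text{ with }\ga>\ga_H,\qquad |\si(a)|\ge c(1+|a|)^{-m}.
\]
Then \eqref{spde} has a solution with bounded moments on the whole line, and its law is unique (Theorem \ref{thm:main}). If $\si$ is bounded, uniqueness holds among all solutions with bounded second moment. No regularity of the solution is assumed.

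As in the theory of Stroock and Varadhan \cite{SV}, we test an arbitrary solution against the solution $V$ of a regularized Kolmogorov equation. The covariance of the noise has order $1-2H$. To pair it with the Hessian of $V$, we have to show that this Hessian has a kernel which is H\"older continuous of order larger than $\frac12-H$ in each variable, uniformly in the regularization (Theorem \ref{thm:hessian}). For this we translate the solution by a small wave packet and remove the translation with Girsanov's theorem. The result is that $V$ is a smooth function of the amplitude, up to an error which is smaller than quadratic and is controlled by the Hessian itself. An $L^1$ contraction property provides the decay in space which is needed on the line.

Several of these ingredients have antecedents. Comparing a solution with its translates is Brandt's approach to Schauder estimates \cite{Br}. Reading derivatives from polynomial approximations goes back to Campanato \cite{Ca}. Balancing differences of high order against a short time error is an idea of Debussche and Romito \cite{DR}. An auxiliary additive noise is also used for a change of measure in \cite{Han2}.

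\medskip\noindent
\textbf{(2)} The increments of a solution over a distance $h$ have size $|h|^H$, so those of $\si(u)$ may have size $|h|^{\ga H}$. On the other hand, the stochastic integral requires $\frac12-H$ derivatives of $\si(u)$ in $L^2$. This leads to the condition $\ga H>\frac12-H$, that is, $\ga>\ga_H$. We show in Theorem \ref{thm:non} that the obstruction is real. In particular, for the Weierstrass coefficient
\begin{equation}\label{weier}
\si_\ga(a)=1+\sum_{j\ge0}2^{-j\ga}\big(1+\cos(2^ja)\big),\qquad 0<\ga<1,
\end{equation}
equation \eqref{spde} has exactly one solution in law if $\ga>\ga_H$, and none if $\ga\le\ga_H$. This is in contrast with white noise, where bounded continuous coefficients always admit weak solutions. Notice that $\ga_H$ tends to $1$ as $H$ decreases to $\frac14$. At that value smooth coefficients also produce a divergent variance, a regime studied in \cite{DG,GT,Ha}.

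\medskip
Section \ref{sec:prelim} describes the noise and the notion of solution. In Section \ref{sec:moments} we show that solutions are automatically H\"older continuous. Section \ref{sec:wp} contains the Hessian estimate, followed by the proofs of uniqueness and existence. Nonexistence is proved in Section \ref{sec:non}.

\section{Preliminaries}\label{sec:prelim}

We fix $H\in(\frac14,\frac12)$ and $T>0$, and set $\beta=\frac12-H$, so that $\ga_H=\beta/H$. The heat kernel and semigroup of $\frac12\partial_x^2$ are $p_t$ and $P_t$. We write
\[
\lb x\rb=1+|x|,\qquad \Delta_hg(x)=g(x+h)-g(x),\qquad \lb g,g'\rb=\int gg'\,dx,\qquad u_t=u(t,\cdot).
\]
The norm of $L^p(\Omega)$ is $\|\cdot\|_p$. The initial condition $u_0$ is deterministic, bounded and H\"older continuous of order $H$. The values of the constants $c,C$ may change from one occurrence to the next.

\subsection{The noise and the notion of solution}

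Let $\ch$ be the homogeneous Sobolev space of order $\beta$, with the norm
\begin{equation}\label{Hnorm}
\|g\|_\ch^2=\iint|g(x)-g(y)|^2k(x,y)\,dxdy,\qquad k(x,y)=H\beta\,|x-y|^{-1-2\beta}.
\end{equation}
The field \eqref{cov} is a cylindrical Wiener process $\{W_t(g),\,g\in\ch\}$; see \cite[Section 2]{HHLNT}. The It\^o integral of a predictable $\ch$-valued process $g$ is written $\int_0^tW(ds,g_s)$. Its quadratic variation is $\int_0^t\|g_s\|_\ch^2ds$.

We shall use the Sobolev inequality $\|g\|_{L^{1/H}}\le C\|g\|_\ch$ in dual form. Set $q=1/(1-H)$. For each $g\in L^q(\R)$ there is a unique $g^\sharp\in\ch$ such that
\begin{equation}\label{sob}
\lb g^\sharp,\psi\rb_\ch=\lb g,\psi\rb\quad\text{for all }\psi\in\ch,\qquad\text{and}\qquad \|g^\sharp\|_\ch\le C\|g\|_{L^q}.
\end{equation}

\begin{definition}\label{def:sol}
A solution of \eqref{spde} on $[0,T]$ consists of a filtered probability space, a cylindrical Wiener process $W$ on $\ch$ for its filtration $(\cf_t)$, and a predictable field $u$ with $\sup_{t,x}\|u(t,x)\|_2<\infty$, such that for all $(t,x)\in[0,T]\times\R$
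\begin{equation}\label{mild}
u(t,x)=P_tu_0(x)+\int_0^tW\big(ds,\,p_{t-s}(x-\cdot)\si(u_s)\big)\quad\text{a.s.},
\end{equation}
where the integrand belongs to $L^2(\Omega\times[0,t];\ch)$. We say that $u$ has bounded moments if $\sup_{t,x}\|u(t,x)\|_p<\infty$ for every $p<\infty$.
\end{definition}

Our regularity assumption on the coefficient is
\begin{equation}\label{hyp}
|\si(a)-\si(a')|\le L\big(|a-a'|^\ga+|a-a'|\big),\qquad a,a'\in\R.
\end{equation}
It holds for $\ga$-H\"older functions, and for Lipschitz functions with any $\ga$.

\subsection{Averages on a grid}

For $n\ge1$, divide $\R$ into the cells $[i/n,(i+1)/n)$. Let $\mu_x$ be $n$ times the indicator of the cell of $x$, and set $\Pi g(x)=\lb g,\mu_x\rb$. If $x$ and $y$ lie in different cells, let $k_n(x,y)$ be the average of $k$ over the product of these cells. Otherwise set $k_n(x,y)=0$. Let $d_n(x,y)\ge|x-y|$ be the diameter of the union of the two cells. Since $2\beta<1$,
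\begin{equation}\label{kn}
k_n\le Cd_n^{-1-2\beta}\le Ck,\qquad\text{and}\qquad k_n\to k\ \text{ off the diagonal}.
\end{equation}
Jensen's inequality then gives, with $C$ independent of $n$,
\begin{equation}\label{Pi}
\|\Pi g\|_\ch^2=\iint\lb g,\mu_x-\mu_y\rb^2k_n(x,y)\,dxdy\le C\|g\|_\ch^2 .
\end{equation}
For fixed $n$ we have $\sup_x\int k_n(x,y)dy<\infty$ and $\Pi g=\int g(y)\mu_y\,dy$. Hence
\begin{equation}\label{Pin}
\|\Pi g\|_\ch\le C_n\min\big(\|g\|_{L^2},\|g\|_{L^1}\big).
\end{equation}

\section{Moment bounds and H\"older continuity of solutions}\label{sec:moments}

Until the end of Section \ref{sec:wp} we fix exponents
\[
\ga_H<\ga<1,\qquad \beta/\ga<\alpha<H .
\]
Let $\cc$ be the space of functions $v:\R\to\R$ such that
\[
\Theta(v):=1+\sup_{x\in\R}\lb x\rb^{-1}\Big(|v(x)|+\sup_{0<|h|\le1}|h|^{-\alpha}|\Delta_hv(x)|\Big)<\infty .
\]

\subsection{Stochastic convolutions}

For a random function $f$ on $\R$ and $p\ge2$, set
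\[
\cn_pf(y)^2=\|f(y)\|_p^2+\int_{|h|\le1}\|\Delta_hf(y)\|_p^2\,|h|^{-1-2\beta}dh .
\]
We omit the index $p$ for deterministic functions. Then $\|\psi\|_\ch^2\le C\int(\cn\psi)^2$, and by Plancherel's identity
\begin{equation}\label{planch}
\int\cn\psi(y)^2dy\le C\int(1+|\xi|^{2\beta})|\hat\psi(\xi)|^2d\xi .
\end{equation}
For deterministic $\psi$, the decomposition
\begin{equation}\label{leib}
(\psi f)(y)-(\psi f)(y')=(\psi(y)-\psi(y'))f(y)+\psi(y')(f(y)-f(y'))
\end{equation}
and Minkowski's inequality give
\begin{equation}\label{prod}
\big\|\,\|\psi f\|_\ch\big\|_p^2\le C\int\Big(\cn\psi(y)^2\|f(y)\|_p^2+\psi(y)^2\cn_pf(y)^2\Big)dy .
\end{equation}
The next lemma is a weighted version of the estimates in \cite[Section 3]{HHLNT}.

\begin{lemma}\label{lem:conv}
Let $R$ be a bounded operator on $\ch$, and let $p\ge2$, $0<a<H$ and $0\le\nu<1$. Suppose that $f$ is predictable and $\cn_pf_s(y)\le m(s)\lb y\rb^\nu$, with $m$ bounded. Set
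$\Phi_t(x)=\int_0^tW(ds,R[p_{t-s}(x-\cdot)f_s])$. Then for $0<|h|\le1$,
\begin{equation}\label{conv}
\|\Phi_t(x)\|_p^2+|h|^{-2a}\|\Delta_h\Phi_t(x)\|_p^2\le C\lb x\rb^{2\nu}\int_0^t(t-s)^{H-a-1}m(s)^2ds .
\end{equation}
If $\nu=0$, then $\|\Phi_t(x)-\Phi_{t'}(x)\|_p\le C|t-t'|^{a/2}\sup m$. If $p$ is large enough, then $\|\Theta(\Phi_t)\|_p\le1+C\sup m$. The constants depend on $R$ only through a bound on its norm.
\end{lemma}

\begin{proof}
By \eqref{planch}, each of the functions
\[
\psi=p_s,\qquad \psi=|h|^{-a}\Delta_hp_s,\qquad \psi=\tau^{-a/2}(p_{s+\tau}-p_s)
\]
satisfies $\int(\cn\psi)^2\le Cs^{H-a-1}$ for $s\le T$. The first two also satisfy $\cn\psi(y)\le Ce^{-|y|}$ for $|y|\ge3$, so for them a weight $\lb y\rb^2$ can be inserted in the integral. The first two assertions now follow from Burkholder's inequality and \eqref{prod}.

For the last one, take $a\in(\alpha,H)$. By Kolmogorov's criterion, the $\alpha$-H\"older norm of $\Phi_t$ on $[j-2,j+2]$ is at most $C\lb j\rb^\nu\sup m$ in $L^p(\Omega)$. It remains to note that $\sum_j\lb j\rb^{(\nu-1)p}<\infty$ for large $p$.
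\end{proof}

We call a random field $v$ \emph{regular} if, for all $p\ge2$ and $a\in(0,H)$,
\[
\|v(t,x)\|_p\le C,\qquad \|v(t,x)-v(t',x')\|_p\le C\big(|t-t'|^{a/2}+|x-x'|^a\big)
\]
on $[0,T]\times\R$. Such a field has a continuous version, which we always choose. The argument above shows that $\sup_t\|\Theta(v_t)\|_p<\infty$ for all $p$.

\subsection{Regularity of an arbitrary solution}

The following lemma does not use \eqref{hyp}. It will be needed again in Section \ref{sec:non}.

\begin{lemma}\label{lem:energy}
Let $\si$ be measurable with at most linear growth, let $u$ be a solution, and set $\Gamma(s,y)=[\cn_2\si(u_s)(y)]^2$. Then
\[
\sup_{z\in\R}\int_0^T\int_{z-1}^{z+1}\Gamma(s,y)\,dyds<\infty .
\]
\end{lemma}

\begin{proof}
By the isometry, $\be\int_0^T\|p_{T-s}(x-\cdot)\si(u_s)\|_\ch^2ds\le\|u(T,x)\|_2^2\le C$. Solve \eqref{leib} for its last term. Since $\|\si(u(s,y))\|_2$ is bounded and $\int_0^T\int(\cn p_s)^2dyds<\infty$, we obtain
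\[
\int_0^T\int p_{T-s}(x-y)^2\,\Gamma(s,y)\,dyds\le C .
\]
Now integrate over $|x-z|\le2$, and use $\inf_{0<s\le T}\int_{-1}^1p_s^2>0$.
\end{proof}

\begin{proposition}\label{prop:reg}
Assume \eqref{hyp} and let $u$ be a solution. If $\si$ is bounded, or if $u$ has bounded moments, then $u$ is regular.
\end{proposition}

\begin{proof}
Set $f=\si(u)$. By Lemma \ref{lem:conv} it suffices to show that $\cn_pf$ is bounded for every $p$.

\smallskip\noindent
\textit{Step 1: The case $p=2$.} For $|h|\le1$, \eqref{hyp} and Jensen's inequality give
\[
\|\Delta_hf_t(x)\|_2^2\le C|h|^{2\ga\alpha}\big(1+|h|^{-2\alpha}\|\Delta_hu_t(x)\|_2^2\big).
\]
By \eqref{mild} and \eqref{prod},
\[
\|\Delta_hu_t(x)\|_2^2\le C|h|^{2\alpha}+C\int_0^t\int|\Delta_hp_{t-s}(x-y)|^2\,\Gamma(s,y)\,dyds .
\]
Since $\ga\alpha>\beta$, it follows that $\Gamma\le C+C\,\ell*\Gamma$. Here the convolution is in space and time, and
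\[
\ell(s,y)=\mathbf 1_{(0,T)}(s)\int_{|h|\le1}|h|^{-2\alpha}|\Delta_hp_s(y)|^2\,|h|^{2\ga\alpha-2\beta-1}dh .
\]
We have $|\Delta_hp_s(y)|\le C|h|^\alpha s^{-\alpha/2}(p_{2s}(y)+p_{2s}(y+h))$. Hence $e^{|y|}\ell(s,y)$ belongs to $L^a(\R^2)$ whenever $a\ge1$ and $a(1+\alpha)<\frac32$, which allows some $a>1$. By Young's inequality, the $N$-fold convolution of $\ell$ is at most $Ce^{-|y|}$ for some large $N$. Iterating $N$ times and using Lemma \ref{lem:energy}, we see that $\Gamma$ is bounded.

\smallskip\noindent
\textit{Step 2: Higher moments.} Suppose that $\cn_pf$ is bounded. Then $\|\Delta_hu_t(x)\|_p\le C|h|^a$ for all $a<H$, so $\||\Delta_hu_t(x)|^\ga\|_{p/\ga}\le C|h|^{\ga\alpha}$. If $\si$ is bounded, the linear term in \eqref{hyp} can be dropped. If $u$ has bounded moments, interpolation between $L^p$ and a high moment, with $a>\alpha$, gives $\|\Delta_hu_t(x)\|_{p/\ga}\le C|h|^{\ga\alpha}$. In both cases $\cn_{p/\ga}f$ is bounded, and we conclude by induction.
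\end{proof}

\section{Existence and uniqueness in law}\label{sec:wp}

We first introduce an auxiliary equation and estimate the Hessian of its transition semigroup. We then deduce uniqueness, and finally construct a solution.

\subsection{An auxiliary equation}

Fix $n\ge1$, $\Lambda\ge1$ and a function $\vs\in C_b^\infty(\R)$ such that
\begin{equation}\label{vs}
\Lambda^{-1}\le\vs\le\Lambda,\qquad |\vs(a)-\vs(a')|\le\Lambda|a-a'|^\ga .
\end{equation}
From now on, constants denoted by $C$ do not depend on $n$, $\Lambda$ or $\vs$. Those denoted by $C_n$ may depend on all three.

Let $W'$ be an independent copy of $W$, and consider the equation
\begin{align}
v_t(x)&=P_tv(x)+\int_0^tW\big(ds,\Pi[p_{t-s}(x-\cdot)\vs(v_s)]\big)+Z_t(x),\label{aux}\\
Z_t(x)&=\int_0^tW'\big(ds,(1-\Pi)p_{t-s}(x-\cdot)\big).\notag
\end{align}
Its multiplicative noise $W_t(\mu_x)$ is function valued. The additive term $Z$ restores nondegeneracy below the scale $1/n$.

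We solve \eqref{aux} in $\X=L^2(\R,w\,dx)$ with $w(x)=e^{-|x|}$. This space contains $\cc$, and $P_t$ is a strongly continuous semigroup on it. The multiplicative term equals $\int_0^tP_{t-s}\Sigma(v_s)dW_s$, where
\[
(\Sigma(v)g)(x)=\vs(v(x))\lb g,\mu_x\rb_\ch .
\]
The map $\Sigma$ is bounded and Lipschitz from $\X$ into the Hilbert--Schmidt operators from $\ch$ to $\X$. Picard iteration, as in \cite[Chapter 7]{DPZ}, thus gives a unique solution for each $v\in\X$, and this solution is a Markov process.

\begin{lemma}\label{lem:mom}
\emph{(i)} For $v\in\cc$ set $\Xi(v)=\Theta(v)+\Lambda^{1/(1-\ga)}$. Then $\sup_{t\le T}\|\Xi(v_t)\|_p\le C\,\Xi(v)$ for each $p$.

\noindent\emph{(ii)} The field $Z$ is regular, uniformly in $n$, and $\sup_x\|Z_t(x)\|_p\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
(i) Let $p$ be large and $M=\sup_t\|\Theta(v_t)\|_p$. This is finite by \eqref{Pin}, the boundedness of $\vs$ and the proof of Lemma \ref{lem:conv}. We have $\cn_p\vs(v_s)(y)\le C\Lambda M^\ga\lb y\rb^\ga$ and $\Theta(P_tv)\le C\Theta(v)$. Lemma \ref{lem:conv} and \eqref{Pi} give $M\le C\Theta(v)+C\Lambda M^\ga$, whence $M\le C\Xi(v)$.

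(ii) Regularity follows from Lemma \ref{lem:conv}. For fixed $s>0$, the function $g=(1-\Pi)p_s(x-\cdot)$ is bounded by $C_s/n$, and its $L^1$ norm and total variation are at most $C_s$. Thus $\|\Delta_hg\|_{L^2}^2\le C_s(|h|\wedge1)/n$, and so $\|g\|_\ch^2\le C_s/n$. Also $\|g\|_\ch^2\le Cs^{H-1}$. Since $Z$ is Gaussian, dominated convergence ends the proof.
\end{proof}

Fix a real function $\vp\in C_c^\infty(\R)$, on which constants may depend, and define
\[
F(v)=e^{i\lb v,\vp\rb},\qquad V(s,v)=\be F(v_{T-s}),\qquad 0\le s\le T,\quad v\in\X .
\]

\begin{lemma}\label{lem:V}
We have
\begin{equation}\label{L1}
|V(s,v)-V(s,v')|\le C\|v-v'\|_{L^1(w)} .
\end{equation}
Moreover, $V(s,\cdot)$ is twice G\^ateaux differentiable on $\X$, the map $(s,v)\mapsto D^2V(s,v)(e_1,e_2)$ is continuous for fixed $e_1,e_2$, and
\begin{equation}\label{crude}
|D^2V(s,v)(e_1,e_2)|\le C_n\min\big(\|e_1\|_\X\|e_2\|_\X,\ \|e_1\|_{L^1}\|e_2\|_{L^\infty}\big).
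\end{equation}
\end{lemma}

\begin{proof}
For a bounded predictable field $c$ and $e\in\X$, consider the linear equation
\begin{equation}\label{lin}
J_t(x)=P_te(x)+\int_0^tW\big(ds,\Pi[p_{t-s}(x-\cdot)c_sJ_s]\big).
\end{equation}
Its unique solution is given by the classical Feynman--Kac formula $J_t(x)=\be_B[e(x+B_t)\mathcal M_t]$. Here $B$ is an independent Brownian motion, and $\mathcal M$ is the stochastic exponential of
\[
s\mapsto\int_0^sW\big(dr,\,c_r(x+B_{t-r})\,\mu_{x+B_{t-r}}\big).
\]
To check this, insert the integral equation of $\mathcal M$, use the stochastic Fubini theorem, and apply the Markov property of $B$ at time $t-s$. Given $B$, the variable $\mathcal M_t$ is positive, has mean one, and has bounded moments. Therefore
\begin{equation}\label{FK}
\be|J_t(x)|\le P_t|e|(x),\qquad \|J_t(x)\|_p\le C_nP_t|e|(x),
\end{equation}
where the last constant also depends on $p$ and $\sup|c|$. The difference of two solutions of \eqref{aux} solves \eqref{lin} with $|c|\le\sup|\vs'|$. Since $P_t|\vp|\le Cw$, we get \eqref{L1}.

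Now let $e_1,e_2$ be bounded. By \eqref{FK} and Taylor's formula for $\vs$, the solution started from $v+z_1e_1+z_2e_2$ is twice differentiable in $z$, in every $L^p(\Omega)$. Its first derivatives $J^1,J^2$ solve \eqref{lin} with $c_s=\vs'(v_s)$. The mixed derivative $J^{12}$ solves the same equation with $e=0$ and with $\vs''(v_s)J^1_sJ^2_s$ added to $c_sJ_s$.

Let $\pi_t$ denote either $(P_te_1^2)^{1/2}(P_te_2^2)^{1/2}$ or $\|e_2\|_{L^\infty}P_t|e_1|$. In both cases $\|J^1_s(x)J^2_s(x)\|_2\le C_n\pi_s(x)$ and $P_{t-s}\pi_s\le\pi_t$. By \eqref{Pin}, the bounded function $m_t(x)=\|J^{12}_t(x)\|_2$ satisfies
\[
m_t^2\le C_n\pi_t^2+C_n\int_0^t(P_{t-s}m_s)^2ds .
\]
Iteration gives $m_t\le C_n\pi_t$. With $t=T-s$ we have
\[
D^2V(s,v)(e_1,e_2)=\be\Big[F(v_t)\big(i\lb J^{12}_t,\vp\rb-\lb J_t^1,\vp\rb\lb J_t^2,\vp\rb\big)\Big],
\]
and \eqref{crude} follows. If $v^j\to v$ in $\X$, then $v^j_t(x)\to v_t(x)$ in $L^p(\Omega)$ for $t>0$, by \eqref{FK}. Dominated convergence in the equations for $J^1,J^2,J^{12}$ then gives the continuity. Finally, by \eqref{crude} and density, the derivatives, the continuity and Taylor's formula extend to all directions in $\X$.
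\end{proof}

For a bounded symmetric bilinear form $K$ on $\X$ and a Hilbert--Schmidt operator $G:\ch\to\X$, let $\Tr_GK=\sum_iK(Gg_i,Gg_i)$, where $(g_i)$ is an orthonormal basis of $\ch$. We write
\[
\cq(v;K)=\Tr_{\Sigma(v)}K,\qquad Z_{s,t}=Z_t-P_{t-s}Z_s .
\]

\begin{lemma}\label{lem:ito}
Let $X_s\in L^2(\Omega;\X)$ be $\cf_s$-measurable, let $G$ be predictable with $\be\int_s^T\|G_t\|_{\rm HS}^2dt<\infty$, and set
\[
X_t=P_{t-s}X_s+\int_s^tP_{t-r}G_rdW_r+Z_{s,t},\qquad K_t=D^2V(t,X_t).
\]
Then
\[
\be[F(X_T)\,|\,\cf_s]-V(s,X_s)=\frac12\,\be\Big[\int_s^T\big(\Tr_{G_t}K_t-\cq(X_t;K_t)\big)dt\,\Big|\,\cf_s\Big].
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:V}, both sides are continuous in $G$. We may thus assume that $G$ is a bounded step process. Let $[t,t']$ be an interval of a fine partition of $[s,T]$, on which $G$ is constant, and put $Y=P_{t'-t}X_t+Z_{t,t'}$.

Then $X_{t'}=Y+\zeta$, while the solution of \eqref{aux} started from $X_t$ at time $t$ equals $Y+\zeta'$ at time $t'$. Both $\zeta$ and $\zeta'$ are integrals against $W$. Up to errors which are $o(\sqrt{t'-t})$ in $L^2(\Omega;\X)$, uniformly in $t$, they equal $G_t(W_{t'}-W_t)$ and $\Sigma(X_t)(W_{t'}-W_t)$. By the Markov property,
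\[
\be[V(t',X_{t'})-V(t,X_t)\,|\,\cf_t]=\be[V(t',Y+\zeta)-V(t',Y+\zeta')\,|\,\cf_t].
\]
Expand both terms to second order at $Y$. The derivative $DV(t',Y)$ is a bounded function of $X_t$ and of the increments of $W'$. It is therefore its conditional mean plus an integral against $W'$, and the first order terms have zero conditional mean.

In the second order terms we may replace the Hessian by $K_t$, at a cost $o(t'-t)$ in $L^1(\Omega)$. Indeed, the Hessian is bounded, it is continuous on finite dimensional spaces of directions, and the variables $\zeta/\sqrt{t'-t}$ and $\zeta'/\sqrt{t'-t}$ are uniformly approximated in $L^2(\Omega;\X)$ by finite dimensional projections. Summing over the partition and letting the mesh go to zero gives the result.
\end{proof}

\subsection{Kernels of bilinear forms}

Choose $\vt\in(0,1)$ with $(1-\vt)\ga\alpha>\beta$. Then choose $\ep>0$ so small that, with $b=\beta+\ep$,
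\begin{equation}\label{param}
b\le(1-\vt)\ga\alpha,\qquad b\le\tfrac14,\qquad \alpha\le H-\ep,\qquad 30\,\ep\le\ga\vt .
\end{equation}
Let $\chi$ be a real even Schwartz function with $\hat\chi=1$ on $[-1,1]$ and $\hat\chi=0$ outside $[-2,2]$. Put $\chi_j=2^j\chi(2^j\cdot)$, $\psi_0=\chi$, and $\psi_j=\chi_j-\chi_{j-1}$ for $j\ge1$. We call
\[
e_{j,x}=2^{jb}\psi_j(\cdot-x)
\]
the \emph{atom} with scale $2^{-j}$ and center $x$. For a bounded symmetric bilinear form $K$ on $\X$ we set
\[
\|K\|_*=\sup_{j,l\ge0}\ \sup_{x,y\in\R}\ \frac{|K(e_{j,x},e_{l,y})|}{\vr(x)+\vr(y)},\qquad \vr(x)=\lb x\rb^{-2}.
\]
In view of \eqref{Hnorm}, we shall evaluate $K$ on two-point measures. For a function $f$, write
\[
f_{xy}=f(x)\delta_x-f(y)\delta_y,\qquad
|f_{xy}|=|f(x)-f(y)|+\big(|f(x)|+|f(y)|\big)(|x-y|\wedge1)^b .
\]

\begin{lemma}\label{lem:kernel}
If $\|K\|_*<\infty$, then $K$ is given on $L^1\cap L^2$ by a bounded $b$-H\"older kernel, of norm at most $C\|K\|_*$. The resulting extension of $K$ to finite measures satisfies
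\begin{equation}\label{dipole}
|K(f_{xy},g_{x'y'})|\le C\|K\|_*\big(\vr(x)+\vr(y)+\vr(x')+\vr(y')\big)\,|f_{xy}|\,|g_{x'y'}| .
\end{equation}
\end{lemma}

\begin{proof}
Let $K_{jl}(x,y)=K(\psi_j(\cdot-x),\psi_l(\cdot-y))$. Since $\psi_j=\chi_{j+1}*\psi_j$, we have for $i,i'\in\{0,1\}$
\[
|\partial_x^i\partial_y^{i'}K_{jl}(x,y)|\le C\|K\|_*\,2^{j(i-b)}2^{l(i'-b)}(\vr(x)+\vr(y)).
\]
The series $\sum_{j,l}K_{jl}$ converges uniformly. Its sum is the kernel of $K$, because $\chi_j*g\to g$ in $L^2$. Now $\sum_j2^{-jb}(1\wedge2^j|h|)\le C|h|^b$. Hence for $|h|,|h'|\le1$ the kernel, its increment by $h$ in one variable, and its rectangular increment by $(h,h')$ are bounded by $C\|K\|_*(\vr(x)+\vr(y))$ times $1$, $|h|^b$ and $|hh'|^b$, respectively. To obtain \eqref{dipole}, write $f_{xy}=(f(x)-f(y))\delta_x+f(y)(\delta_x-\delta_y)$, and similarly for $g$.
\end{proof}

Let $f^n_{xy}=f\mu_x-f\mu_y$. This is the average of $f_{x'y'}$ over $x'$ and $y'$ in the cells of $x$ and $y$. By \eqref{Pi}, the covariance of $\Sigma(v)W_1$ is $\iint k_n\,f^n_{xy}\otimes f^n_{xy}\,dxdy$ with $f=\vs(v)$. Thus
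\begin{equation}\label{Q}
\cq(v;K)=\iint k_n(x,y)\,K(f^n_{xy},f^n_{xy})\,dxdy,\qquad f=\vs(v).
\end{equation}
The function $\kappa(h)=(|h|\wedge1)^{2b}|h|^{-1-2\beta}$ decreases in $|h|$, and it is integrable because $b>\beta$. By \eqref{kn},
\begin{equation}\label{kappa}
k_n(x,y)\,(d_n(x,y)\wedge1)^{2b}\le C\kappa(x-y).
\end{equation}
We denote by $[K]$ the smallest constant such that, for all $v,v'\in\cc$,
\begin{equation}\label{bracket}
|\cq(v;K)-\cq(v';K)|\le[K]\,\big(\Theta(v)+\Theta(v')\big)^2\int|v-v'|^{\ga\vt}dx .
\end{equation}

\begin{lemma}\label{lem:trace}
We have $[K]\le C\Lambda^3\|K\|_*$. In addition, $\sup_{s,v}[D^2V(s,v)]\le C_n$.
\end{lemma}

\begin{proof}
Set $f=\vs(v)-\vs(v')$, $g=\vs(v)+\vs(v')$ and $\bar\Theta=\Theta(v)+\Theta(v')$. By symmetry of $K$,
\begin{equation}\label{Qdiff}
\cq(v;K)-\cq(v';K)=\iint k_n(x,y)\,K(f^n_{xy},g^n_{xy})\,dxdy .
\end{equation}
For $K=D^2V(s,\cdot)$, the second bound in \eqref{crude} shows that this is at most $C_n\|f\|_{L^1}$ in modulus. Since $|f|\le\Lambda|v-v'|^{\ga\vt}$, the second assertion follows.

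Suppose now that $\|K\|_*<\infty$. As $k_n$ and $g^n_{xy}$ are constant on products of cells, we may replace $f^n_{xy}$ by $f_{xy}$ in \eqref{Qdiff}. Let $m=\lb x\rb\wedge\lb y\rb$ and $d=|x-y|\wedge1$. The increments of $f$ and $g$ between $x$ and $y$ are at most $C\Lambda\bar\Theta md^{\ga\alpha}$. For $f$ we interpolate this bound with $|f(x)|+|f(y)|$. By \eqref{param} we get
\[
|f_{xy}|\le C\Lambda\bar\Theta\,m\,d^b\big(|f(x)|^\vt+|f(y)|^\vt\big),\qquad |g_{xy}|\le C\Lambda\bar\Theta\,m\,d^b .
\]
The weight in \eqref{dipole} is at most $Cm^{-2}$ when $x',y'$ lie in the cells of $x,y$. Together with \eqref{kappa}, this bounds \eqref{Qdiff} by
\[
C\Lambda^2\bar\Theta^2\|K\|_*\iint\kappa(x-y)\big(|f(x)|^\vt+|f(y)|^\vt\big)dxdy .
\]
Since $|f|^\vt\le\Lambda|v-v'|^{\ga\vt}$, the proof is complete.
\end{proof}

\subsection{A uniform bound for the Hessian}

We come to the main estimate of the paper.

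\begin{theorem}\label{thm:hessian}
Let $A=12/\ep$. There is a constant $C$, independent of $n$, $\Lambda$ and $\vs$, such that
\[
\|D^2V(s,v)\|_*\le C\,\Xi(v)^A,\qquad 0\le s\le T,\quad v\in\cc .
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:trace}, the quantity
\[
S=\sup_{s\le T,\ v\in\cc}\ \Xi(v)^{-A}\,[D^2V(s,v)]
\]
is finite. Fix $s$, $v$, and two atoms $e_1,e_2$ with scales $r_1\le r_2$ and centers $x_1,x_2$. We want to estimate $\partial_1\partial_2U(0)$, where
\[
U(z)=V(s,v+z_1e_1+z_2e_2),\qquad z\in\R^2 .
\]
Fix an integer $N\ge6/\ep$, and write $\Xi=\Xi(v)$ and $\bar\vr=\vr(x_1)\vee\vr(x_2)$. Set
\[
\la_*=\big(c_0\,\bar\vr\,\Xi^{-6}\big)^{1/\ep},\qquad \la_0=\la_*\wedge r_1^{3/2}.
\]
The number $c_0\in(0,1)$ will be chosen at the end, and the constants $C$ below do not depend on it. Since $\Lambda\le\Xi$, we have $\Lambda^4\la_0^\ep\le1$.

\smallskip\noindent
\textit{Step 1: Bounds for atoms.} Let $e$ be one of the two atoms, with scale $r$ and center $x$. For $t\le T$, $i\in\{0,1\}$ and any $M$,
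\[
|\partial_y^iP_te(y)|\le C_M\,r^{-1-b-i}\lb(y-x)/r\rb^{-M}.
\]
Let $\la\le\la_0$ and $|a|\le N\la$. Since $\la\le r^{3/2}$, \eqref{param} gives
\[
\la r^{-1-b}\le r^{H-\ep}\le r^\alpha,\qquad \la r^{-1-b}\le\la^{(1-2b)/3}\le\la^{1/6}.
\]
Consequently
\begin{equation}\label{atom}
\Theta(aP_te)\le C,\qquad \int|aP_te|^{\ga\vt}dy\le Cr\la^{5\ep},\qquad \|P_te\|_{L^q}^2\le Cr^{-1-2\ep}.
\end{equation}
If $r<1$, the Fourier transform of $e$ is supported in $\{\frac1{2r}\le|\xi|\le\frac2r\}$. In that case the second bound holds with an extra factor $e^{-ct/r^2}$.

\smallskip\noindent
\textit{Step 2: Translation of the solution.} Let $(v_t)_{t\ge s}$ solve \eqref{aux}, started from $v$ at time $s$. Consider a deterministic path
\[
\phi_t=P_{t-s}\phi_s+\int_s^tP_{t-t'}h_{t'}\,dt',\qquad\text{with}\quad h\in L^2([s,T];L^q),\quad \sup_t\Theta(\phi_t)\le C .
\]
With $f_t=\vs(v_t)$, define
\[
g_t=\frac{\Pi h_t}{\Pi f_t},\qquad g'_t=h_t-f_tg_t .
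\]
Then $\Pi g_t=g_t$ and $\Pi g'_t=0$, so that
\begin{equation}\label{control}
f_t\,\Pi g_t+(1-\Pi)g'_t=h_t .
\end{equation}
By \eqref{vs}, the $L^q$ norms of $g_t$ and $g_t'$ are at most $2\Lambda^2\|h_t\|_{L^q}$. The martingale
\[
M_t=\int_s^tW(dr,g_r^\sharp)+\int_s^tW'\big(dr,(g'_r)^\sharp\big)
\]
depends linearly on $h$, and \eqref{sob} shows that
\begin{equation}\label{cost}
\lb M\rb_T\le C\Lambda^4\int_s^T\|h_t\|_{L^q}^2dt .
\end{equation}
Observe that no regularity of $f_t$ enters this bound.

Let $\mathcal E=\exp(-M_T-\frac12\lb M\rb_T)$. Under the measure $\mathcal E\,d\bp$, the processes
\[
W_t(\psi)+\int_s^t\lb g_r,\psi\rb dr\qquad\text{and}\qquad W'_t(\psi)+\int_s^t\lb g'_r,\psi\rb dr
\]
are independent cylindrical Wiener processes. By \eqref{control}, $X_t=v_t+\phi_t$ has the form considered in Lemma \ref{lem:ito} for these noises, with $G_t=\Sigma(v_t)$. Hence, with $K_t=D^2V(t,X_t)$,
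\[
\be[\mathcal EF(v_T+\phi_T)]-V(s,v+\phi_s)=\frac12\,\be\Big[\mathcal E\int_s^T\big(\cq(v_t;K_t)-\cq(v_t+\phi_t;K_t)\big)dt\Big].
\]
By \eqref{bracket}, the integrand is at most $CS\,\Xi(v_t)^{A+2}\int|\phi_t|^{\ga\vt}$ in modulus. The Cauchy--Schwarz inequality and Lemma \ref{lem:mom} give
\begin{equation}\label{shift}
\big|V(s,v+\phi_s)-\be[\mathcal EF(v_T+\phi_T)]\big|\le CS\,\Xi^{A+2}\,\|\mathcal E\|_2\int_s^T\!\!\int|\phi_t|^{\ga\vt}dydt .
\end{equation}

\smallskip\noindent
\textit{Step 3: Approximation by polynomials.} Let $\la\le\la_0$ and $z\in[0,N\la]^2$. We remove each atom on its own time scale. Namely, we apply \eqref{shift} to
\[
\phi_t=\sum_{i=1}^2z_i\Big(1-\frac{t-s}{\tau_i}\Big)_+P_{t-s}e_i,\qquad \tau_i=\frac{\la^{2-4\ep}}{r_i},
\]
for which $h_t=-\sum_iz_i\tau_i^{-1}\mathbf 1_{\{t-s<\tau_i\}}P_{t-s}e_i$. By \eqref{atom},
\[
\int_s^T\!\!\int|\phi_t|^{\ga\vt}dydt\le C\sum_i\tau_ir_i\la^{5\ep}\le C\la^{2+\ep}.
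\]
Furthermore $M=z_1M^1+z_2M^2$, where $M^1$ and $M^2$ do not depend on $z$. Using \eqref{cost}, \eqref{atom}, $r_i\ge\la$ and $\Lambda^4\la^\ep\le1$, we find
\[
\lb M^i\rb_T\le C\Lambda^4\tau_i^{-1}r_i^{-1-2\ep}=C\Lambda^4\la^{4\ep-2}r_i^{-2\ep}\le C\la^{\ep-2}.
\]
In particular $\|\mathcal E\|_2\le C$.

The process $v_t$ does not depend on $z$ either. Therefore, in
\[
\be[\mathcal EF(v_T+\phi_T)]=\be\Big[F(v_T)\exp\Big(i\lb\phi_T,\vp\rb-M_T-\tfrac12\lb M\rb_T\Big)\Big],
\]
the dependence on $z$ is explicit. Since $|\lb P_te_i,\vp\rb|\le C$, this is a smooth function of $z'=\la^{\ep/2-1}z$, whose derivatives of order $N+1$ are bounded by $C$ on $[0,N]^2$. As $|z'|\le C\la^{\ep/2}$, it differs from its Taylor polynomial of degree $N$ by at most $C\la^{N\ep/2}\le C\la^3$. So there is a polynomial $R_\la$ of degree at most $N$ such that
\begin{equation}\label{poly}
\sup_{[0,N\la]^2}|U-R_\la|\le C\la^{2+\ep}\big(1+S\,\Xi^{A+2}\big).
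\end{equation}

Choose numbers $a_0,\dots,a_N$ such that $\sum_ja_jR(j)=R'(0)$ for all polynomials $R$ of degree at most $N$ in one variable. Set
\[
\cd_\la U=\la^{-2}\sum_{j,l=0}^Na_ja_l\,U(j\la,l\la).
\]
Then $\cd_\la R_\la=\cd_{\la/2}R_\la$, and \eqref{poly} gives $|\cd_\la U-\cd_{\la/2}U|\le C\la^\ep(1+S\Xi^{A+2})$. Since $U$ is of class $C^2$, we have $\cd_\la U\to\partial_1\partial_2U(0)$ as $\la\to0$. Summing over $\la=2^{-j}\la_0$, we obtain
\begin{equation}\label{tele}
|\partial_1\partial_2U(0)-\cd_{\la_0}U|\le C\la_0^\ep\big(1+S\,\Xi^{A+2}\big).
\end{equation}

\smallskip\noindent
\textit{Step 4: The largest amplitude.} Because $\sum_ja_j=0$,
\[
|\cd_{\la_0}U|\le C\la_0^{-2}\sup_{z\in[0,N\la_0]^2}|U(z_1,z_2)-U(0,z_2)| .
\]
Suppose first that $\la_0=r_1^{3/2}<\la_*$, so that $r_1<1$. In this case the heat flow removes the first atom. We use \eqref{shift} with $h=0$, with $\phi_t=z_1P_{t-s}e_1$, and with $v+z_2e_2$ in place of $v$. Note that $\Xi(v+z_2e_2)\le C\Xi$. The rapid decay of $\hat\vp$ gives $|\lb\phi_T,\vp\rb|\le C\la_0r_1^3$. The exponential factor in Step 1 gives $\int_s^T\int|\phi_t|^{\ga\vt}\le Cr_1^3\la_0^{5\ep}$. Since $r_1^3=\la_0^2$,
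\begin{equation}\label{top1}
|\cd_{\la_0}U|\le C\la_0^\ep\big(1+S\,\Xi^{A+2}\big).
\end{equation}

Suppose next that $\la_0=\la_*$. Then $r_1^{-b}\le\la_*^{-1}$. Since $\|e_1\|_{L^1(w)}\le C_Mr_1^{-b}\lb x_1\rb^{-M}$ for every $M$, we have $\|e_1\|_{L^1(w)}\le C\la_*^{-1}\bar\vr^{\,1+2/\ep}$. The bound \eqref{L1} now yields
\begin{equation}\label{top2}
|\cd_{\la_0}U|\le C\la_*^{-2}\,\bar\vr^{\,1+2/\ep}=Cc_0^{-2/\ep}\,\bar\vr\,\Xi^A .
\end{equation}

\smallskip\noindent
\textit{Step 5: Conclusion.} We have $\la_0^\ep\le c_0\bar\vr\,\Xi^{-6}\le c_0\bar\vr\,\Lambda^{-3}\Xi^{-2}$. Combining \eqref{tele}, \eqref{top1} and \eqref{top2}, and taking the supremum over the atoms, we get
\begin{equation}\label{close}
\|D^2V(s,v)\|_*\le C\big(c_0^{-2/\ep}+c_0\Lambda^{-3}S\big)\,\Xi(v)^A .
\end{equation}
By Lemma \ref{lem:trace}, it follows that $S\le C\Lambda^3c_0^{-2/\ep}+Cc_0S$. Choose $c_0$ such that $Cc_0\le\frac12$. Since $S$ is finite, $S\le C\Lambda^3$. Inserting this in \eqref{close} proves the theorem.
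\end{proof}

\subsection{Uniqueness in law}

Theorem \ref{thm:hessian} is polynomial in $\Lambda$. For this reason the coefficient only needs to be nondegenerate in the sense of moments.

\begin{theorem}\label{thm:uniq}
Let $\si\ge0$ satisfy \eqref{hyp} with $\ga\in(\ga_H,1)$. All solutions with initial condition $u_0$ such that
\begin{equation}\label{negmom}
\sup_{t\le T,\,x\in\R}\be\big[|u(t,x)|^p+\si(u(t,x))^{-p}\big]<\infty\qquad\text{for every }p\ge1
\end{equation}
have the same law on $C([0,T]\times\R)$.
\end{theorem}

\begin{proof}
Let $u$ be such a solution. It is regular by Proposition \ref{prop:reg}. We enlarge the probability space so that it carries $W'$. For $\Lambda\ge1\vee2L$ let $\bar\si=(\si\vee\Lambda^{-1})\wedge\Lambda$, and let $\vs$ be a mollification of $\bar\si$ at scale $1/n$. Then \eqref{vs} holds. The corresponding function $V=V_{\Lambda,n}$ does not depend on the solution $u$. We claim that for $s<T$,
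\begin{equation}\label{claim}
\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\ \be\big|\be[F(u_T)\,|\,\cf_s]-V_{\Lambda,n}(s,u_s)\big|=0 .
\end{equation}

\smallskip\noindent
\textit{Step 1: Comparison with the auxiliary equation.} Set $X_t=P_{1/n}u_t+Z_t$. By Lemma \ref{lem:mom}, this field is regular uniformly in $n$, and $\sup_x\|X_t(x)-u_t(x)\|_p\to0$. In view of \eqref{L1}, we may replace $u_T$ and $u_s$ in \eqref{claim} by $X_T$ and $X_s$.

By the stochastic Fubini theorem, $X$ has the form required in Lemma \ref{lem:ito}, with
\[
(G_tg)(x)=\lb g,\,p_{1/n}(x-\cdot)\si(u_t)\rb_\ch .
\]
The integrability of $\|G_t\|_{\rm HS}^2$ follows from \eqref{prod}. For fixed $t$ write
\[
f=\si(u_t),\qquad \bar f=\bar\si(u_t),\qquad g=\vs(X_t),\qquad K=D^2V(t,X_t).
\]
Theorem \ref{thm:hessian} gives, uniformly in $n$ and $t$,
\begin{equation}\label{Kmom}
\big\|\,\|K\|_*\big\|_2\le C\Lambda^{A/(1-\ga)} .
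\end{equation}
By \eqref{Hnorm} and \eqref{Q}, the integrand in Lemma \ref{lem:ito} equals
\begin{equation}\label{two}
\iint\Big(k(x,y)\,K(P_{1/n}f_{xy},P_{1/n}f_{xy})-k_n(x,y)\,K(g^n_{xy},g^n_{xy})\Big)dxdy .
\end{equation}

\smallskip\noindent
\textit{Step 2: The limit in $n$.} Let $d=|x-y|\wedge1$. The fields $f$ and $\bar f$ are bounded in $L^4(\Omega)$, and their increments are at most $Cd^{\ga\alpha}$ in that norm. The same holds for $g$, with a constant depending on $\Lambda$. We apply \eqref{dipole}, \eqref{kappa} and \eqref{Kmom}, noting that $P_{1/n}f_{xy}$ is an average of translates of $f_{xy}$ and that $P_{1/n}\vr\le C\vr$. It follows that both terms in \eqref{two} are bounded in $L^1(\Omega)$ by
\[
C_\Lambda(\vr(x)+\vr(y))\,\kappa(x-y).
\]
This function is integrable on $\R^2$ and does not depend on $n$.

Now fix $x\ne y$. The kernel of $K$ is H\"older continuous with norm at most $C\|K\|_*$. Moreover $k_n(x,y)\to k(x,y)$ and $\sup_z\|g(z)-\bar f(z)\|_4\to0$. Hence the integrand in \eqref{two} differs from
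\[
k(x,y)\big(K(f_{xy},f_{xy})-K(\bar f_{xy},\bar f_{xy})\big)=k(x,y)\,K\big((f-\bar f)_{xy},(f+\bar f)_{xy}\big)
\]
by a quantity which tends to zero in $L^1(\Omega)$.

\smallskip\noindent
\textit{Step 3: The limit in $\Lambda$.} Let $\eta_\Lambda=\sup_{t,x}\|(\si-\bar\si)(u(t,x))\|_4$. Interpolating as in Lemma \ref{lem:trace}, we see that the $L^4(\Omega)$ norm of $|(f-\bar f)_{xy}|$ is at most $C\eta_\Lambda^\vt d^b$. That of $|(f+\bar f)_{xy}|$ is at most $Cd^b$. By Step 2, dominated convergence, \eqref{dipole} and \eqref{Kmom}, the upper limit in \eqref{claim} is at most $C\Lambda^{A/(1-\ga)}\eta_\Lambda^\vt$. Finally,
\[
|\si-\bar\si|\le\si\mathbf 1_{\{\si>\Lambda\}}+\mathbf 1_{\{\si<1/\Lambda\}},
\]
so \eqref{negmom} shows that $\eta_\Lambda$ decays faster than any power of $\Lambda$. This proves \eqref{claim}.

\smallskip\noindent
\textit{Step 4: Identification of the law.} Let $0=t_0<t_1<\dots<t_m\le T$, and let $\vp_1,\dots,\vp_m\in C_c^\infty(\R)$. Apply \eqref{claim} with horizon $t_m$, with $s=t_{m-1}$ and with $\vp=\vp_m$. It shows that $\be\exp(i\sum_j\lb u_{t_j},\vp_j\rb)$ is determined by the law of $(u_{t_0},\dots,u_{t_{m-1}})$. By induction on $m$, any two solutions satisfying \eqref{negmom} have the same finite dimensional distributions.
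\end{proof}

\subsection{Construction of a solution}

Existence follows from a compactness argument, as in \cite{Ge,HHLNT,HW}, and it does not require nondegeneracy. Let $\si_n$ be a mollification of $\si$ at scale $1/n$. It is Lipschitz, satisfies \eqref{hyp} with the same constant, and converges uniformly to $\si$. Since $\|P_{1/n}g\|_\ch\le C_n\|g\|_{L^2}$, Picard iteration gives a unique regular solution of
\begin{equation}\label{un}
u^n_t(x)=P_tu_0(x)+\int_0^tW\big(ds,P_{1/n}[p_{t-s}(x-\cdot)\si_n(u^n_s)]\big).
\end{equation}

\begin{proposition}\label{prop:exist}
Assume \eqref{hyp} with $\ga\in(\ga_H,1)$. The laws of $u^n$ are tight on $C([0,T]\times\R)$, equipped with locally uniform convergence. Every limit point is the law of a solution with bounded moments.
\end{proposition}

\begin{proof}
Let
\[
m(t)=1+\sup_x\|u^n_t(x)\|_p+\sup_{x,\ 0<|h|\le1}|h|^{-\alpha}\|\Delta_hu^n_t(x)\|_p .
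\]
Since $\ga\alpha>\beta$, we have $\cn_p\si_n(u^n_t)\le Cm(t)$. The operator $P_{1/n}$ is a contraction of $\ch$, so \eqref{conv} gives
\[
m(t)^2\le C+C\int_0^t(t-s)^{H-\alpha-1}m(s)^2ds .
\]
By the singular Gronwall lemma, $m$ is bounded uniformly in $n$. Lemma \ref{lem:conv} shows that the fields $u^n$ are uniformly regular, and tightness follows.

By Skorokhod's theorem, along a subsequence, copies $(u^n,W^n)$ of the pairs $(u^n,W)$ converge almost surely in $C([0,T]\times\R)^2$ to a pair $(u,W)$. The field $u$ is regular, and $W$ is a cylindrical Wiener process for the filtration generated by $(u,W)$. Fix $(t,x)$, and for $s<t$ set
\[
N^n_s=P_{t-s}u^n_s(x)-P_tu_0(x),\qquad g^n_s=P_{1/n}[p_{t-s}(x-\cdot)\si_n(u^n_s)] .
\]
Define $N_s$ in the same way from $u$, and let $g_s=p_{t-s}(x-\cdot)\si(u_s)$. Then $N^n_s\to N_s$ in every $L^p(\Omega)$. By \eqref{prod} and dominated convergence, $\be\int_0^t\|g^n_s-g_s\|_\ch^2ds\to0$.

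For a step function $\psi$, the processes
\[
N^n_s,\qquad (N^n_s)^2-\int_0^s\|g^n_r\|_\ch^2dr,\qquad N^n_sW^n_s(\psi)-\int_0^s\lb g^n_r,\psi\rb_\ch\,dr
\]
are martingales, and this property passes to the limit. Hence $N_s-\int_0^sW(dr,g_r)$ is a martingale with zero variance. Letting $s\uparrow t$ gives \eqref{mild}.
\end{proof}

We can now state the well-posedness theorem.

\begin{theorem}\label{thm:main}
Let $\frac14<H<\frac12$, and assume that:
\begin{enumerate}
\item $u_0$ is bounded and H\"older continuous of order $H$;
\item $\si$ satisfies \eqref{hyp} for some $\ga\in(\frac1{2H}-1,1)$;
\item there are $c>0$ and $m\ge0$ such that $|\si(a)|\ge c(1+|a|)^{-m}$ for all $a\in\R$.
\end{enumerate}
Then \eqref{spde} has a solution with bounded moments on $[0,T]$, all such solutions have the same law, and the solutions of \eqref{un} converge to this law. If $\si$ is bounded, uniqueness in law holds among all solutions in the sense of Definition \ref{def:sol}.
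\end{theorem}

\begin{proof}
The function $\si$ has constant sign. Replacing $(\si,W)$ by $(-\si,-W)$ if necessary, we may assume that it is positive. By (3), every solution with bounded moments satisfies \eqref{negmom}. The first assertions thus follow from Proposition \ref{prop:exist} and Theorem \ref{thm:uniq}. If $\si$ is bounded, every solution has bounded moments by Proposition \ref{prop:reg}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} makes no claim about pathwise uniqueness. For coefficients which vanish somewhere, our uniqueness statement is the conditional one in Theorem \ref{thm:uniq}.
\end{remark}

\section{Nonexistence at and below the critical exponent}\label{sec:non}

In this section $\ga\in(0,1)$ is arbitrary. We consider coefficients such that, for all $a,a'$ and all sufficiently short intervals $J$,
\begin{equation}\label{rough}
0<c\le\si\le C,\qquad |\si(a)-\si(a')|\le C|a-a'|^\ga,\qquad \osc_J\si\ge c|J|^\ga .
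\end{equation}
The first lemma is classical, and we include its short proof.

\begin{lemma}\label{lem:weier}
The function $\si_\ga$ defined in \eqref{weier} satisfies \eqref{rough}.
\end{lemma}

\begin{proof}
The H\"older bound follows from $\sum_j2^{-j\ga}(1\wedge2^j|h|)\le C|h|^\ga$. Let $\eta$ be a Schwartz function such that $\hat\eta$ is supported in $(\frac12,2)$ and $\hat\eta(1)=1$. For all $a$ and $j\ge0$,
\[
\Big|\int\big(\si_\ga(a+2^{-j}z)-\si_\ga(a)\big)\eta(z)\,dz\Big|=\tfrac12\,2^{-j\ga}.
\]
For a large fixed $M$, the region $|z|>M$ contributes at most $\frac142^{-j\ga}$, by the H\"older bound. So the oscillation of $\si_\ga$ on $[a-M2^{-j},a+M2^{-j}]$ is at least $c2^{-j\ga}$.
\end{proof}

\subsection{Local linearization}

Let $Y_t(x)=\int_0^tW(ds,p_{t-s}(x-\cdot))$. For smooth coefficients, the increments of $u$ are known to be close to those of $Y$ multiplied by $\si(u)$; see \cite{QTWX} for the present noise. We need an averaged version of this fact which assumes no regularity of $u$. Let $\av$ denote the average over $\omega\in\Omega$, $t\in[T/2,T]$ and $x\in[0,1]$.

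\begin{lemma}\label{lem:lin}
Let $\si$ be bounded and measurable, let $u$ be a solution, and set $f=\si(u)$. Then
\[
\av\,\big|\Delta_hu_t(x)-f_t(x)\Delta_hY_t(x)\big|^2=o(h^{2H})\qquad\text{as }h\downarrow0 .
\]
\end{lemma}

\begin{proof}
Let $\psi_s=\Delta_hp_s$. By Plancherel's identity and \eqref{planch},
\[
\int_0^T\!\!\int\psi_s^2\le Ch,\qquad \int_0^T\!\!\int(\cn\psi_s)^2\le Ch^{2H},\qquad \int_h^T\!\!\int(\cn\psi_s)^2\le Ch .
\]
For fixed $\eta>0$ and $h<\eta/4$ we also have $\int_0^T\int_{|y|>\eta}(\cn\psi_s)^2\le C_\eta h$. Indeed, the increments of length at most $\eta/2$ contribute $C_\eta h^2$, since the heat kernel is smooth away from the origin. The longer ones contribute at most $C_\eta\int_0^T\int\psi_s^2$.

Write
\[
\Delta_hu_t(x)-f_{t-h}(x)\Delta_hY_t(x)=\Delta_hP_tu_0(x)+I_1-f_{t-h}(x)I_2+I_3,
\]
where
\begin{gather*}
I_1=\int_0^{t-h}W\big(ds,\psi_{t-s}(x-\cdot)f_s\big),\qquad I_2=\int_0^{t-h}W\big(ds,\psi_{t-s}(x-\cdot)\big),\\
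I_3=\int_{t-h}^tW\big(ds,\psi_{t-s}(x-\cdot)(f_s-f_{t-h}(x))\big).
\end{gather*}
The deterministic term is $O(h)$. We estimate the integrals by \eqref{prod}. By Lemma \ref{lem:energy}, the terms containing $\Gamma$ have average at most $C\int_0^T\int\psi_s^2\le Ch$. Therefore $\av(I_1^2+I_2^2)\le Ch$, and
\[
\av I_3^2\le C_\eta h+Ch^{2H}\sup_{0\le s\le h,\ |y|\le\eta}\av\,|f_{t-s}(x-y)-f_{t-h}(x)|^2 .
\]
The supremum tends to zero as $h,\eta\to0$, by continuity of translations in $L^2$. Since $2H<1$, the lemma holds with $f_{t-h}(x)$ in place of $f_t(x)$. Finally, $\av|f_t(x)-f_{t-h}(x)|^4\to0$ and $\av|\Delta_hY_t(x)|^4\le Ch^{4H}$, which allows us to replace one by the other.
\end{proof}

\subsection{Divergence of the stochastic integral}

\begin{theorem}\label{thm:non}
Let $\frac14<H<\frac12$, and let $\si$ satisfy \eqref{rough} with $0<\ga\le\frac1{2H}-1$. Then \eqref{spde} has no solution on $[0,T]$, for any $T>0$ and any initial condition $u_0$.
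\end{theorem}

\begin{proof}
Suppose that $u$ is a solution, and let $f=\si(u)$. For $t\in[T/2,T]$, $x\in[0,1]$ and small $r>0$, consider the centered Gaussian process
\[
Y^r(z)=r^{-H}\Delta_{rz}Y_t(x),\qquad z\in[0,1].
\]
The variance of $\Delta_hY_t(x)$ is a constant multiple of $\int(1-e^{-t\xi^2})|e^{ih\xi}-1|^2|\xi|^{-1-2H}d\xi$. It is thus comparable to $h^{2H}$ for $0<h\le1$. By Kolmogorov's criterion, there are constants $c_1,C_1>0$, independent of $(t,x,r)$, such that with probability at least $\frac12$,
\begin{equation}\label{good}
|Y^r(1)|\ge c_1\qquad\text{and}\qquad |Y^r(z)-Y^r(z')|\le C_1|z-z'|^{H/2}\quad\text{on }[0,1].
\end{equation}
Define
\[
\zeta_r(z)=r^{-\ga H}\Big(\si\big(u_t(x)+r^Hf_t(x)Y^r(z)\big)-\si(u_t(x))\Big).
\]
On the event \eqref{good}, the argument of $\si$ sweeps an interval of length at least $cr^H$. By \eqref{rough}, the oscillation of $\zeta_r$ on $[0,1]$ is then bounded below, and its H\"older constant of order $\ga H/2$ is bounded above. Both bounds are deterministic and independent of $(t,x,r)$. Hence
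\[
\av\int_0^1\zeta_r(z)^2dz\ge c>0 .
\]
On the other hand, Lemma \ref{lem:lin} and Jensen's inequality give, uniformly in $z\in[0,1]$,
\[
\av\,\big|r^{-\ga H}\Delta_{rz}f_t(x)-\zeta_r(z)\big|^2\le C\Big(r^{-2H}\,\av\,|\Delta_{rz}u_t(x)-f_t(x)\Delta_{rz}Y_t(x)|^2\Big)^\ga\longrightarrow0 .
\]
So there is $r_0\in(0,1)$ such that
\[
\frac1r\int_0^r\av\,|\Delta_hf_t(x)|^2dh\ge c\,r^{2\ga H},\qquad 0<r\le r_0 .
\]
Multiply by $r^{-1-2\beta}$ and integrate over $(0,r_0)$. By Fubini's theorem, the left side is at most $C\,\av\,\Gamma(t,x)$, which is finite by Lemma \ref{lem:energy}. The right side is infinite, because $\ga H\le\beta$. This contradiction ends the proof.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:non}, together with Lemma \ref{lem:weier}, give the announced dichotomy.

\begin{corollary}
Let $\frac14<H<\frac12$ and $0<\ga<1$. Equation \eqref{spde} is well posed in law for every $\ga$-H\"older coefficient bounded between two positive constants if and only if $\ga>\frac1{2H}-1$. For the coefficient \eqref{weier}, there is exactly one solution in law when $\ga>\frac1{2H}-1$, and there is no solution otherwise.
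\end{corollary}

\begin{remark}
Let $\si$ be Lipschitz and bounded between two positive constants. Then $\si+\eta\,\si_{\ga_H}$ satisfies \eqref{rough} with $\ga=\ga_H$, for every $\eta>0$. Existence is therefore destroyed by perturbations which are arbitrarily small in the critical H\"older norm.
\end{remark}

\end{document}
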